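# Shape equivalences and classifying spaces over compact bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a map of compact Hausdorff spaces of finite shape dimension that induces bijections on homotopy classes of maps to all CW complexes also induces weak equivalences of mapping spaces. Thus, for such spaces, every shape equivalence is a strong shape equivalence. With no assumption on dimension, the same holds for truncated targets, and every shape equivalence of continua is a pointed shape equivalence. The method also shows that every movable continuum is pointed movable, which answers a question of Borsuk. It further shows that every weak proper homotopy equivalence of connected finite-dimensional locally finite complexes is a proper homotopy equivalence, which answers a question of Chapman and Siebenmann in finite dimensions. We apply these results to principal bundles and other stacks over compact spaces.

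**Contents**

1. Introduction
2. Recollections on shape
3. Supports of cohomology classes
4. Main theorem for inverse systems
5. Main theorem for compact spaces
6. Movable continua
7. Application: Proper homotopy equivalences
8. Application: Stacks over compact spaces
9. References

## 1. Introduction

We prove a nonvanishing result for the cohomology of inverse systems of complexes (Proposition 3.2) and use it to control the effect of free homotopies on fundamental groups. In §1.1 we describe the consequences for classifying spaces, obtained in §5 and §8. In §1.4 we describe the consequences for movability and proper homotopy, obtained in §6 and §7. Earlier work and the method are discussed in §1.7.

### 1.1. Concordance classes and concordance spaces

Let $F$ be a simplicial presheaf on topological spaces that satisfies homotopy descent for numerable open covers. Pavlov [2022, §8] proves that the concordance space $\mathcal CF(X)$ is weakly equivalent to the mapping space $\operatorname{Map}(X,K)$, where $K=|\mathcal CF(*)|$, provided that $X$ has the homotopy type of a CW complex. This has a set-level shadow: concordance classes over $X$ correspond to homotopy classes $[X,K]$. For bases of CW homotopy type, the sets detect equivalences of the spaces, since a map $X\to Y$ that induces bijections $[Y,K]\to[X,K]$ for all $K$ is a homotopy equivalence.

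Numerable covers were introduced to handle arbitrary bases, and numerable bundles over any base are classified by homotopy classes (Dold [1963]). Do the sets still detect equivalences of the spaces when the base is, say, a compact subset of $\mathbf R^n$?

This is an old problem. A map $f\colon X\to Y$ is a *shape equivalence* if $[Y,K]\to[X,K]$ is a bijection for every CW complex $K$. For compact spaces, it is a *strong shape equivalence* if $\operatorname{Map}(Y,K)\to\operatorname{Map}(X,K)$ is always a weak equivalence (Dydak–Nowak [2002]). The second notion is the one used for ∞-topoi, see Lurie [2009, §7.1.6] and Mair [2026]. Whether the two coincide is a question that goes back to Chapman–Siebenmann [1976.b] and Edwards–Hastings [1976.c]. It appears in the problem list of Dydak–Segal [1990].

**Theorem 1.2.** Let $f\colon X\to Y$ be a shape equivalence of compact Hausdorff spaces and let $K$ be a CW complex. The map
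$$f^*\colon\operatorname{Map}(Y,K)\to\operatorname{Map}(X,K)$$
is a weak equivalence in each of the following cases.

- One of $X$ and $Y$ has finite shape dimension, for example, finite covering dimension.
- The homotopy groups of $K$ vanish above some degree.

*Proof.* See Theorem 5.4. ∎

We do not settle the remaining case, in which the shape dimension is infinite and $K$ is not truncated. The main step, however, needs no assumption on dimension. It answers, for continua, the question studied by Dydak–Geoghegan [1982.a].

**Theorem 1.3.** If $f\colon X\to Y$ is a shape equivalence of continua and $x\in X$, then $f\colon(X,x)\to(Y,f(x))$ is a pointed shape equivalence.

*Proof.* See Theorem 5.1. ∎

### 1.4. Movability and proper homotopy

Movability (Definition 6.1) was introduced by Borsuk [1969]. It allows one to pass between inverse systems of polyhedra and their limits. Theorems involving homotopy groups require its pointed version, and Borsuk asked whether the two versions agree for continua. See Dydak–Segal [1990].

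**Theorem 1.5.** Every movable continuum is pointed movable, for every base point. A continuum that is shape dominated by a pointed 1-movable continuum is pointed 1-movable.

*Proof.* See Theorems 6.3 and 6.4. ∎

Chapman–Siebenmann [1976.b] asked whether every weak proper homotopy equivalence (Definition 7.1) is a proper homotopy equivalence.

**Theorem 1.6.** Every weak proper homotopy equivalence between connected, finite-dimensional, locally finite simplicial complexes is a proper homotopy equivalence.

*Proof.* See Theorem 7.3. ∎

Nothing is assumed here about the number of ends or the homotopy types of their neighborhoods.

### 1.7. Earlier work and the method

To our knowledge, the questions answered by Theorems 1.2, 1.3, and 1.5 were open even for finite-dimensional metric continua.

Edwards–Hastings [1976.c, 1976.d] proved that shape equivalent metric compacta are strong shape equivalent, and that a weak proper homotopy equivalence is weakly properly homotopic to a proper homotopy equivalence. In both cases the equivalence they construct may differ from the given map.

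The difficulty lies in base points. A free homotopy changes a homomorphism of fundamental groups by a conjugation, and in an inverse system infinitely many conjugations accumulate. This produces unsplit homotopy idempotents (Freyd–Heller [1993], and independently Dydak and Minc). It also produces a 1-movable continuum that is not pointed 1-movable (Dydak [1977.a]). The closest positive result is the theorem of Hastings–Heller [1982.b] that homotopy idempotents on finite-dimensional complexes split. It gives Theorem 1.5 for continua that are shape dominated by a finite complex.

Hastings and Heller use the homology of the group generated by the conjugating elements. We make that group act on a small set. For a system of finite complexes, we find a compactly supported cohomology class on a covering space of one term that survives to all later terms. At each stage it is carried by finitely many components of the covering, and homotopies permute the components that carry it. The pigeonhole principle then yields the needed relations among the conjugating elements.

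The passage from fundamental groups to the final statements follows the classical Whitehead theorems of shape theory and proper homotopy theory. We include these arguments for completeness.

## 2. Recollections on shape

The material of this section is standard, see Mardešić–Segal [1982.c]. Compact spaces are Hausdorff, and a *continuum* is a nonempty connected compact space. Metrizability is not assumed. Base points of CW complexes are vertices.

**Definition 2.1.** For a compact space $X$ and a nonempty CW complex $K$, let $\operatorname{Map}(X,K)$ be the Kan complex whose $k$-simplices are the maps $X\times\Delta^k\to K$. Thus $[X,K]=\pi_0\operatorname{Map}(X,K)$. A pointed map is a *pointed shape equivalence* if it induces bijections on pointed homotopy classes of maps to all pointed CW complexes.

We call $K$ *truncated* if, for some $n$, we have $\pi_jK=0$ for all $j\ge n$ and all base points. The space $X$ has *shape dimension at most* $d$ if every map from $X$ to a CW complex is homotopic to a map that factors through a finite complex of dimension at most $d$. This condition is invariant under shape equivalences.

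**Lemma 2.2.** Let $A$ be a closed subset of a compact space $Z$.

1. If $A$ is the intersection of a downward directed family of closed subsets $Z_\lambda$, then $\operatorname{colim}\operatorname{Map}(Z_\lambda,K)\to\operatorname{Map}(A,K)$ is an acyclic Kan fibration. The same holds for pointed maps, given a base point in $A$.
2. The restriction $\operatorname{Map}(Z,K)\to\operatorname{Map}(A,K)$ is a Kan fibration.

*Proof.* A map from a closed subset of a compact space to $K$ lands in a finite subcomplex, which is a Euclidean neighborhood retract. By the Tietze theorem, it extends to a neighborhood. For (1), apply this to the subset $Z_\lambda\times\partial\Delta^k\cup A\times\Delta^k$ of $Z_\lambda\times\Delta^k$. Every neighborhood of this subset contains some $Z_\mu\times\Delta^k$. Part (2) is Borsuk's homotopy extension theorem, which follows from the same extension property. ∎

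**Lemma 2.3.** A compact pair $(Y,X)$ is the limit of a directed inverse system of compact polyhedral pairs $(Y_\lambda,X_\lambda)$ such that
$$\operatorname{colim}\operatorname{Map}(Y_\lambda,K)\to\operatorname{Map}(Y,K),\qquad \operatorname{colim}\operatorname{Map}(X_\lambda,K)\to\operatorname{Map}(X,K)$$
are weak equivalences for all $K$. If $X$ and $Y$ are continua with a base point in $X$, the polyhedra can be taken connected, and the assertion also holds for pointed maps.

*Proof.* Embed $Y$ in a cube $[0,1]^I$. An index $\lambda$ consists of a finite set $J\subset I$ and compact polyhedral neighborhoods $Y_\lambda\supset X_\lambda$ of the projections of $Y$ and $X$ in $[0,1]^J$. For continua, we require these neighborhoods to be connected. Put $\mu\ge\lambda$ if the coordinate projection is defined and maps $(Y_\mu,X_\mu)$ into $(Y_\lambda,X_\lambda)$. The sets $Y_\lambda\times[0,1]^{I\setminus J}$ have intersection $Y$ and project to $Y_\lambda$ by pointed homotopy equivalences, and likewise for $X$. Now apply Lemma 2.2(1). ∎

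**Definition 2.4.** Let $g,g'\colon Z\to Z'$ be pointed maps of connected CW complexes. We write $g\simeq_\gamma g'$ if there is a free homotopy from $g$ to $g'$ along which the base point traverses a loop of class $\gamma\in\pi_1Z'$. We call $\gamma$ the *track* of the homotopy. In this situation $g_*(\alpha)=\gamma\,g'_*(\alpha)\,\gamma^{-1}$.

The relation $\simeq_1$ is pointed homotopy, and we denote it by $\simeq$. By the homotopy extension property, every map is freely homotopic to a pointed one. Moreover, given $\gamma$ and either of $g$ and $g'$, the other can be chosen so that $g\simeq_\gamma g'$.

**Definition 2.5.** A *system* is an inverse system, indexed by a directed set, in the pointed homotopy category of connected CW complexes. We write $p$ for all bonding maps of a system $\mathbf X=(X_\lambda)$ and $q$ for those of $\mathbf Y=(Y_\lambda)$. A *morphism* $\mathbf f\colon\mathbf X\to\mathbf Y$ of systems with the same indexing set is a family of pointed maps $f_\lambda\colon X_\lambda\to Y_\lambda$ with $f_\lambda p\simeq qf_\mu$ for $\mu\ge\lambda$.

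- The morphism is a *free equivalence* if every $\lambda$ admits $\mu\ge\lambda$ and $r\colon Y_\mu\to X_\lambda$ such that $rf_\mu$ is freely homotopic to $p$ and $f_\lambda r$ is freely homotopic to $q$.
- It is a *pointed equivalence* if $r$ and both homotopies can be taken pointed.
- It is *$\pi_1$-surjective* if every $\lambda$ admits $\mu\ge\lambda$ with $q_*\pi_1Y_\mu\subset f_{\lambda*}\pi_1X_\lambda$.

**Remark 2.6.** (Morita's lemma.) A morphism is a free equivalence if and only if $\operatorname{colim}[Y_\lambda,K]\to\operatorname{colim}[X_\lambda,K]$ is a bijection for all $K$. Indeed, surjectivity for $K=X_\lambda$ provides $r$ and the first homotopy. Injectivity for $K=Y_\lambda$ provides the second homotopy after increasing $\mu$. The converse is immediate. The same argument applies to pointed equivalences and pointed homotopy classes.

## 3. Supports of cohomology classes

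For a pointed connected CW complex $Z$, we identify local systems on $Z$ with left $\pi_1Z$-modules $M$. Then $H^*(Z;M)$ is the cohomology of $\operatorname{Hom}_{\pi_1Z}(C_*(\tilde Z),M)$, where $\tilde Z$ is the universal cover. If $Z$ is finite and $\pi_1Z\to\pi$ is a homomorphism, then $H^*(Z;\mathbf Z\pi)$ is the compactly supported cohomology of the associated $\pi$-covering.

The next definition is needed only for the infinite complexes of §7.

**Definition 3.1.** A map $h\colon Z'\to Z$ of CW complexes is *small* if the following holds: for every family $(M_i)$ of local systems on $Z$ and every $b\in H^j(Z;\bigoplus M_i)$, the class $h^*b$ comes from the cohomology of $Z'$ with coefficients in a finite subsum. A system is *tame* if every $\lambda$ admits $\mu\ge\lambda$ such that the bonding map from the $\mu$th term to the $\lambda$th term is small.

Smallness is invariant under free homotopy, and a composite with a small factor is small. The identity of a finite complex is small, so every system of finite complexes is tame.

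The proof of the following proposition uses dimension-shifting classes familiar from Lusternik–Schnirelmann theory (Berstein [1976.a]). The dimensions of the complexes $Y_\lambda$ need not be bounded.

**Proposition 3.2.** Let $\mathbf Y$ be a tame system, let $\kappa$ be an index such that $Y_\kappa$ is finite-dimensional, and put $\pi=\pi_1Y_\kappa$. There are an index $\beta\ge\kappa$, an integer $w$, and a class $a\in H^w(Y_\beta;\mathbf Z\pi)$ whose pullback to $Y_\lambda$ is nonzero for every $\lambda\ge\beta$.

*Proof.* For a $\pi$-module $M$, put
$$h^j(M)=\operatorname*{colim}_{\lambda\ge\kappa}H^j(Y_\lambda;M).$$
Short exact sequences of modules induce long exact sequences of these groups. We must show that $h^*(\mathbf Z\pi)\ne0$. Suppose otherwise. By tameness, $h^*(L)=0$ for every free $\mathbf Z\pi$-module $L$.

Starting with $M_0=\mathbf Z$, choose exact sequences
$$0\to M_{j+1}\to L_j\to M_j\to0$$
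with $L_j$ free. The connecting homomorphisms $h^j(M_j)\to h^{j+1}(M_{j+1})$ are injective. Hence $1\in h^0(\mathbf Z)=\mathbf Z$ has nonzero image in $h^j(M_j)$ for every $j$. By naturality, this image comes from $H^j(Y_\kappa;M_j)$. That group vanishes for $j>\dim Y_\kappa$, a contradiction. ∎

**Definition 3.3.** Fix $\pi$, $\beta$, and $a$ as in Proposition 3.2. Let $g\colon Z\to Y_\beta$ be a pointed map from a connected CW complex, and let $G(g)\subset\pi$ be the image of $\pi_1Z$. As a left $\pi_1Z$-module,
$$\mathbf Z\pi=\bigoplus_C\mathbf Z[C],$$
where $C$ runs over the right cosets $G(g)x$. The *support* $S(g)\subset\pi$ is the union of those cosets $C$ for which the projection of $g^*a$ to $H^w(Z;\mathbf Z[C])$ is nonzero.

**Lemma 3.4.** Let $g,g'\colon Z\to Y_\beta$ and $h\colon Z'\to Z$ be pointed maps of connected CW complexes.

1. We have $G(gh)\subset G(g)$ and $S(gh)\subset S(g)$.
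2. Suppose $g\simeq_\gamma g'$, and let $u\in\pi$ be the image of $\gamma$. Then $G(g)=uG(g')u^{-1}$ and $S(g)=uS(g')$. Also, $g^*a=0$ if and only if $g'^*a=0$.
3. Suppose $h$ is small. Then $S(gh)$ is contained in finitely many right cosets of $G(g)$. If moreover $(gh)^*a\ne0$, then $S(g)\ne\varnothing$.

*Proof.* (1) Each right coset $C'$ of $G(gh)$ lies in a right coset $C$ of $G(g)$, and the projection to $\mathbf Z[C']$ factors through $\mathbf Z[C]$. So if the $C$-component of $g^*a$ vanishes, the $C'$-component of $(gh)^*a$ vanishes too.

(2) Let $\tilde g$ and $\tilde g'$ be the pointed lifts to the universal covers. The homotopy lifts to a homotopy from $\tilde g$ to $\gamma\tilde g'$, equivariant with respect to $g_*$. If $c$ is an equivariant cocycle representing $a$, then $c\circ\tilde g$ is therefore cohomologous to
$$c\circ\gamma\tilde g'=u\cdot(c\circ\tilde g').$$
Left multiplication by $u$ is an isomorphism from $\mathbf Z\pi$, with $\pi_1Z$ acting through $g'$, to $\mathbf Z\pi$, with $\pi_1Z$ acting through $g$. We have just seen that it carries $g'^*a$ to $g^*a$. It carries the summand of $G(g')x$ to the summand of $G(g)ux$.

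(3) By smallness, $(gh)^*a$ comes from a subsum $\mathbf Z[C_1]\oplus\dots\oplus\mathbf Z[C_d]$, where the $C_i$ are right cosets of $G(g)$. Hence $S(gh)\subset C_1\cup\dots\cup C_d$. Furthermore, $(gh)^*a$ is the sum of the pullbacks of the $C_i$-components of $g^*a$. If $S(g)$ is empty, this sum is zero. ∎

Taking $h$ to be the identity, we see that if $Z$ is finite and $g^*a\ne0$, then $S(g)$ is a nonempty finite union of right cosets of $G(g)$.

## 4. Main theorem for inverse systems

The goal of this section is Theorem 4.4. Lemma 4.1 makes one of the two homotopies in a free equivalence pointed and records the track of the other. Proposition 4.2 lets these tracks act on a support and deduces $\pi_1$-surjectivity. Lemma 4.3 then removes the tracks.

**Lemma 4.1.** Let $\mathbf f\colon\mathbf X\to\mathbf Y$ be a free equivalence, and let $\mu\ge\lambda$ be as in Definition 2.5. There are a pointed map $r\colon Y_\mu\to X_\lambda$ and an element $\gamma\in\pi_1Y_\lambda$ such that
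$$rf_\mu\simeq p,\qquad q\simeq_\gamma f_\lambda r.$$
They have the following properties.

1. We have $\gamma^{-1}(q_*\pi_1Y_\mu)\gamma\subset f_{\lambda*}\pi_1X_\lambda$.
2. The map $qf_\mu\colon X_\mu\to Y_\lambda$ admits a homotopy to itself with track $\gamma$.

*Proof.* Start with a pointed map $r'$ as in Definition 2.5, so that $r'f_\mu\simeq_\delta p$ for some $\delta$. Choose $r$ with $r'\simeq_\delta r$. Then $rf_\mu\simeq p$. The map $f_\lambda r$ is still freely homotopic to $q$, which provides $\gamma$. Property (1) follows from Definition 2.4. Property (2) follows from
$$qf_\mu\simeq_\gamma f_\lambda rf_\mu\simeq f_\lambda p\simeq qf_\mu.\qquad∎$$

**Proposition 4.2.** If $\mathbf Y$ is a tame system of finite-dimensional complexes, every free equivalence $\mathbf f\colon\mathbf X\to\mathbf Y$ is $\pi_1$-surjective.

*Proof.* The system $\mathbf X$ is tame. Indeed, with $r$ as in Lemma 4.1 and $\nu\ge\mu$, the bonding map $X_\nu\to X_\lambda$ is homotopic to $rqf_\nu$, and $q\colon Y_\nu\to Y_\mu$ is small for large $\nu$.

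Fix an index $\kappa$ and choose $\pi$, $\beta$, and $a$ by Proposition 3.2. For $\lambda\ge\kappa$, let $G_\lambda$ and $H_\lambda$ be the images of $\pi_1Y_\lambda$ and $\pi_1X_\lambda$ in $\pi$. We must find $\lambda$ with $G_\lambda\subset H_\kappa$.

For $\lambda\ge\beta$, let $T_\lambda$ be the support of $qf_\lambda\colon X_\lambda\to Y_\beta$. By Lemma 3.4, these sets decrease as $\lambda$ increases. The pullback of $a$ to each $X_\lambda$ is nonzero, because some bonding map $Y_\mu\to Y_\beta$ factors through $X_\lambda$ up to free homotopy. Since $\mathbf X$ is tame, Lemma 3.4(3) gives two conclusions. Every $T_\lambda$ is nonempty. For some $\lambda_0\ge\beta$, the set $T_{\lambda_0}$ lies in a finite number $d$ of right cosets of $H_\beta$.

Apply Lemma 4.1 repeatedly to obtain indices $\lambda_0\le\lambda_1\le\dots\le\lambda_{d+1}$ and tracks $\gamma_n\in\pi_1Y_{\lambda_n}$ for $0\le n\le d$. Let $u_n\in G_{\lambda_n}$ be the image of $\gamma_n$. Lemma 4.1(1) gives
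$$u_n^{-1}\,G_{\lambda_{n+1}}\,u_n\subset H_{\lambda_n}\subset H_\beta.\tag{$*$}$$
Precompose the homotopy of Lemma 4.1(2) with $X_{\lambda_{d+1}}\to X_{\lambda_{n+1}}$ and postcompose it with $Y_{\lambda_n}\to Y_\beta$. By Lemma 3.4(2),
$$u_nT_{\lambda_{d+1}}=T_{\lambda_{d+1}}\qquad(0\le n\le d).$$

Pick $x\in T_{\lambda_{d+1}}$. The $d+1$ elements $u_n^{-1}x$ belong to $T_{\lambda_{d+1}}\subset T_{\lambda_0}$, so two of them lie in the same right coset of $H_\beta$. Cancelling $x$, we find $k<l$ and $h\in H_\beta$ such that $u_k^{-1}=hu_l^{-1}$, that is, $u_l=u_kh$.

Now $u_l\in G_{\lambda_l}\subset G_{\lambda_{k+1}}$. Together with $(*)$, this yields
$$G_{\lambda_{k+1}}=u_l^{-1}G_{\lambda_{k+1}}u_l=h^{-1}\bigl(u_k^{-1}G_{\lambda_{k+1}}u_k\bigr)h\subset H_\beta\subset H_\kappa.\qquad∎$$

The next reduction is well known, compare Dydak–Geoghegan [1982.a].

**Lemma 4.3.** A $\pi_1$-surjective free equivalence is a pointed equivalence.

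*Proof.* Given $\kappa$, choose $\lambda\ge\kappa$ and $r\colon Y_\lambda\to X_\kappa$ with $rf_\lambda\simeq p$. Choose $\mu\ge\lambda$ with $q_*\pi_1Y_\mu\subset f_{\lambda*}\pi_1X_\lambda$. Finally, choose $\nu\ge\mu$, $r'\colon Y_\nu\to X_\mu$, and $\gamma\in\pi_1Y_\mu$ with $q\simeq_\gamma f_\mu r'$.

Write $q_*\gamma=f_{\lambda*}\delta$ with $\delta\in\pi_1X_\lambda$, and choose $s\colon Y_\nu\to X_\lambda$ with $s\simeq_\delta pr'$. Both $f_\lambda s$ and $q\colon Y_\nu\to Y_\lambda$ are homotopic to $f_\lambda pr'$ with track $q_*\gamma$. Hence $f_\lambda s\simeq q$. The map $rq\colon Y_\nu\to X_\kappa$ now satisfies
$$rqf_\nu\simeq rf_\lambda p\simeq p,\qquad f_\kappa rq\simeq f_\kappa rf_\lambda s\simeq f_\kappa ps\simeq qf_\lambda s\simeq q.\qquad∎$$

Combining Proposition 4.2 and Lemma 4.3, we obtain the following.

**Theorem 4.4.** If $\mathbf Y$ is a tame system of finite-dimensional complexes, every free equivalence $\mathbf X\to\mathbf Y$ is a pointed equivalence. In particular, this holds for every system $\mathbf Y$ of finite complexes.

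We will use pointed equivalences through the following consequence.

**Lemma 4.5.** Let $(Y_\lambda,X_\lambda)$ be an inverse system of pointed pairs of connected CW complexes whose inclusions form a pointed equivalence. Every $\lambda$ admits $\nu\ge\lambda$ such that $\pi_k(Y_\nu,X_\nu)\to\pi_k(Y_\lambda,X_\lambda)$ is trivial for all $k\ge1$.

*Proof.* Choose $\lambda\le\mu\le\nu$ so that pointed maps $r$ and pointed homotopies exist for both steps. Let $\xi\in\pi_k(Y_\nu,X_\nu)$. Its boundary dies in $Y_\nu$, hence in $X_\mu$. So the image of $\xi$ in $\pi_k(Y_\mu,X_\mu)$ comes from $\pi_kY_\mu$. The image of $\pi_kY_\mu$ in $\pi_kY_\lambda$ comes from $\pi_kX_\lambda$, and therefore dies in $\pi_k(Y_\lambda,X_\lambda)$. ∎

**Example 4.6.** Theorem 4.4 fails for arbitrary systems. The following is a variant of the well-known shift on the infinite symmetric group, compare Arlin–Christensen [2023].

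Let $G_n$ be the group of finitely supported permutations of $\{0\}\cup\{n+1,n+2,\dots\}$, and let $H_n$ be the stabilizer of $0$. Conjugation by the transposition of $0$ and $n+1$ maps $G_{n+1}$ onto $H_n$ and fixes $H_{n+1}$ pointwise. So the maps $\mathrm BH_n\to\mathrm BG_n$ form a free equivalence. It is not $\pi_1$-surjective, since no $G_n$ fixes $0$.

## 5. Main theorem for compact spaces

Mapping cylinders of maps between compact spaces, reduced or not, are compact. We may therefore assume throughout this section that $f\colon X\to Y$ is the inclusion of a closed subset.

**Theorem 5.1.** A shape equivalence $X\subset Y$ of continua is a pointed shape equivalence for every base point in $X$.

*Proof.* Choose connected polyhedral pairs $(Y_\lambda,X_\lambda)$ by Lemma 2.3. By Remark 2.6, their inclusions form a free equivalence. It is a pointed equivalence by Theorem 4.4. The pointed versions of Remark 2.6 and Lemma 2.3 finish the proof. ∎

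**Lemma 5.2.** If $X\subset Y$ is a shape equivalence of continua and $K$ is truncated, then $\operatorname{Map}(Y,K)\to\operatorname{Map}(X,K)$ is a weak equivalence.

*Proof.* Keep the pairs $(Y_\lambda,X_\lambda)$ from the preceding proof, and triangulate them. We claim that for all $n$ and $\lambda$ there is $\mu\ge\lambda$ such that the bonding map $Y_\mu\to Y_\lambda$ is homotopic rel $X_\mu$ to a map $\varphi$ sending the $n$-skeleton $Y_\mu^{(n)}$ into $X_\lambda$.

For $n=0$ this follows from connectedness. For $n>0$, choose $\nu\ge\lambda$ by Lemma 4.5 and apply the claim for $n-1$ to $\nu$. After composing with $Y_\nu\to Y_\lambda$, every $n$-simplex represents the trivial element of $\pi_n(Y_\lambda,X_\lambda)$. It can therefore be deformed into $X_\lambda$ rel its boundary. Extending these deformations proves the claim.

By Lemma 2.3, it suffices to show that
$$\operatorname{colim}\operatorname{Map}(Y_\lambda,K)\to\operatorname{colim}\operatorname{Map}(X_\lambda,K)$$
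is an acyclic Kan fibration. A lifting problem is given by a map
$$g\colon W_\lambda=Y_\lambda\times\partial\Delta^k\cup X_\lambda\times\Delta^k\to K.$$
Suppose $\pi_jK=0$ for $j\ge n$, where $n\ge1$, and choose $\mu$ and $\varphi$ as in the claim. The map $g\circ(\varphi\times\mathrm{id})$ is defined on $W_\mu\cup Y_\mu^{(n)}\times\Delta^k$. The remaining cells of $Y_\mu\times\Delta^k$ have dimension greater than $n$, so the map extends over them. Its restriction to $W_\mu$ is homotopic to the pullback of $g$. By homotopy extension, the pullback of $g$ extends over $Y_\mu\times\Delta^k$ as well. ∎

**Lemma 5.3.** Lemma 5.2 holds for arbitrary compact spaces.

*Proof.* If $U\subset Y$ is open and closed, then $[Y,K]=[U,K]\times[Y\setminus U,K]$, and similarly for $X$. Hence $U\cap X\subset U$ is a shape equivalence. A component $C$ of $Y$ is the intersection of the open and closed sets containing it. By Lemma 2.2(1), $C\cap X\subset C$ is a shape equivalence. Taking a two-point target shows that $C\cap X$ is a continuum. By Lemmas 5.2 and 2.2(2), the map $\operatorname{Map}(C,K)\to\operatorname{Map}(C\cap X,K)$ is an acyclic Kan fibration for truncated $K$.

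Now take a map $g\colon Y\times\partial\Delta^k\cup X\times\Delta^k\to K$. For each component $C$, it extends over $C\times\Delta^k$. By neighborhood extension, it extends over $U\times\Delta^k$ for some open and closed $U\supset C$. These sets $U$ cover $Y$, and the cover has a finite refinement by disjoint open sets. The corresponding extensions together extend $g$ over $Y\times\Delta^k$. ∎

**Theorem 5.4.** Let $X\subset Y$ be a shape equivalence of compact spaces. If $K$ is truncated, or if $X$ or $Y$ has finite shape dimension, then $\operatorname{Map}(Y,K)\to\operatorname{Map}(X,K)$ is a weak equivalence.

*Proof.* The first case is Lemma 5.3. In the second case both spaces have shape dimension at most some $d$. For $n>d$, attach cells of dimension greater than $n$ to $K$ to obtain a truncated complex $K'$. We claim that $\operatorname{Map}(Y,K)\to\operatorname{Map}(Y,K')$ is $(n-d)$-connected.

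A relative homotopy class of degree $k$ is represented by a map from $Y$ to the space of maps $(D^k,S^{k-1})\to(K',K)$. That space has the homotopy type of a CW complex by Milnor [1959, Theorem 3]. So, up to homotopy, the map factors through a finite complex $L$ of dimension at most $d$. If $k+d\le n$, the resulting map
$$(L\times D^k,L\times S^{k-1})\to(K',K)$$
deforms into $K$ by cellular approximation. This proves the claim, and the same argument applies to $X$.

By Lemma 5.3 for $K'$, the map $\operatorname{Map}(Y,K)\to\operatorname{Map}(X,K)$ induces bijections on $\pi_j$ for $j<n-d$ and all base points. Since $n$ is arbitrary, it is a weak equivalence. ∎

## 6. Movable continua

**Definition 6.1.** (Borsuk [1969], Mardešić–Segal [1982.c, Chapter II].) Let $Y$ be a pointed continuum, and let $\mathbf Y$ be a system of finite complexes for $Y$ as in Lemma 2.3.

- The continuum is *movable* if every $\lambda$ admits $\mu\ge\lambda$, called a *movability index*, such that for every $\nu\ge\lambda$ the bonding map $Y_\mu\to Y_\lambda$ factors through $Y_\nu\to Y_\lambda$ up to free homotopy.
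- It is *pointed movable* if the same holds with pointed maps and pointed homotopies.
- It is *pointed 1-movable* if, for every $\kappa$, the images of the groups $\pi_1Y_\lambda$ in $\pi_1Y_\kappa$ are eventually constant.
- It is *shape dominated* by a continuum $Z$ if $\mathbf Y$ is a retract of a system for $Z$ in the pro-category of the free homotopy category.

These notions do not depend on the chosen systems.

**Lemma 6.2.** Let $G'\subset G$ be subgroups of $\pi$, and let $S\subset\pi$ be a nonempty finite union of right cosets of $G$. If $t\in\pi$ satisfies $tS\subset S$ and $tGt^{-1}\subset G'$, then $G'=G$.

*Proof.* Pick $x\in S$. All $t^ix$ with $i\ge0$ lie in $S$, so two of them lie in the same right coset of $G$. Hence $t^k\in G$ for some $k>0$, and
$$G=t^kGt^{-k}\subset tGt^{-1}\subset G'.\qquad∎$$

**Theorem 6.3.** Every movable continuum $Y$ is pointed movable, for every base point.

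*Proof.* Fix $\kappa$ and choose $\pi$, $\beta$, and $a$ by Proposition 3.2. For $\lambda\ge\beta$, let $G_\lambda$ and $S_\lambda$ be the group and the support of the bonding map $Y_\lambda\to Y_\beta$. By Lemma 3.4, $S_\lambda$ is a nonempty finite union of right cosets of $G_\lambda$.

Let $\mu$ be a movability index for $\beta$, and let $\nu\ge\mu$. There is a pointed map $r\colon Y_\mu\to Y_\nu$ with $q\simeq_\gamma qr$ as maps to $Y_\beta$, for some $\gamma$. If $u\in\pi$ is the image of $\gamma$, Lemma 3.4 gives
$$u^{-1}G_\mu u\subset G_\nu\subset G_\mu,\qquad u^{-1}S_\mu\subset S_\nu\subset S_\mu.$$
By Lemma 6.2, $G_\nu=G_\mu$. Thus $Y$ is pointed 1-movable.

Now let $\mu'$ be a movability index for $\mu$, and let $\nu\ge\mu$. Choose a pointed map $r\colon Y_{\mu'}\to Y_\nu$ with $q\simeq_\gamma qr$ as maps to $Y_\mu$. The image of $\gamma$ in $\pi$ lies in $G_\mu=G_\nu$, so it is also the image of some $\delta\in\pi_1Y_\nu$. Choose $s\simeq_\delta r$. Then $qs\simeq q$ as maps $Y_{\mu'}\to Y_\kappa$. The indices $\nu\ge\mu$ are cofinal, so $\mu'$ is a pointed movability index for $\kappa$. ∎

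**Theorem 6.4.** If a continuum $Y$ is shape dominated by a pointed 1-movable continuum $Z$, then $Y$ is pointed 1-movable.

*Proof.* Fix $\kappa$, and define $\pi$, $\beta$, $a$, $G_\lambda$, and $S_\lambda$ as in the preceding proof. Let $(Z_\alpha)$ be a system of finite complexes for $Z$. Represent the $\beta$-component of the retraction by a pointed map $Z_{\alpha_0}\to Y_\beta$. For $\alpha\ge\alpha_0$, let $d_\alpha\colon Z_\alpha\to Y_\beta$ be its composite with the bonding map.

The groups $G(d_\alpha)$ are eventually equal to a fixed group $\Gamma$. From then on, the supports $S(d_\alpha)$ form a decreasing family of finite unions of right cosets of $\Gamma$. So there are $\alpha_1$ and $\Sigma$ such that $G(d_\alpha)=\Gamma$ and $S(d_\alpha)=\Sigma$ for all $\alpha\ge\alpha_1$.

Because $\mathbf Y$ is a retract, some bonding map $Y_\mu\to Y_\beta$ factors through $d_{\alpha_1}$ up to free homotopy. By Lemma 3.4, there is $u\in\pi$ with
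$$G_\mu\subset u\Gamma u^{-1},\qquad S_\mu\subset u\Sigma.$$
Let $\nu\ge\mu$. Because the retraction is a morphism of pro-objects, some $d_\alpha$ with $\alpha\ge\alpha_1$ factors through $Y_\nu\to Y_\beta$ up to free homotopy. So there is $v\in\pi$ with
$$\Gamma\subset vG_\nu v^{-1},\qquad \Sigma\subset vS_\nu\subset vS_\mu.$$
Lemma 6.2 with $t=(uv)^{-1}$ gives $G_\nu=G_\mu$. ∎

**Corollary 6.5.** A metrizable continuum that is movable, or is shape dominated by a locally connected metrizable continuum, has the shape of a locally connected metrizable continuum.

*Proof.* By Krasinkiewicz [1977.b], a metrizable continuum is pointed 1-movable if and only if it has the shape of a locally connected metrizable continuum. Combine this with the proof of Theorem 6.3 and with Theorem 6.4. ∎

## 7. Application: Proper homotopy equivalences

**Definition 7.1.** Two proper maps $U\to V$ are *weakly properly homotopic* if, for every compact $B\subset V$, there are a compact $A\subset U$ and a homotopy between the maps that sends $(U\setminus A)\times[0,1]$ into $V\setminus B$. A proper map is a *weak proper homotopy equivalence* if it has a proper inverse up to weak proper homotopy.

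Neighborhoods of an end are infinite complexes, and their system need not be tame. The following lemma shows that a track that obstructs $\pi_1$-surjectivity forces the smallness we need.

**Lemma 7.2.** Let $(Y,A)$ be a CW pair with finitely many cells outside $A$, and let $g\colon Z\to A$ be a map from a connected CW complex. Suppose $H\colon Z\times[0,1]\to Y$ is a homotopy from $g$ to itself, and for some $z\in Z$ the loop $H(z,-)$ is not homotopic rel endpoints to a loop in $A$. Then $g\colon Z\to Y$ is small.

*Proof.* Let $R$ be the local system on $Y$ whose stalk at $y$ is freely generated by the homotopy classes of paths from $y$ to $A$, with the endpoint allowed to move in $A$. Constant paths define $e\in H^0(A;R)$, with coboundary $\delta e\in H^1(Y,A;R)$.

Pulling $e$ back along the two ends of $H$ and transporting to time $0$ gives two sections $e_0$ and $e_1$ of $g^*R$. Their values at a point are basis elements: the class of the constant path and the class of the path traced by $H$. They differ at $z$, hence everywhere. Taking the coefficient of $e_1$ therefore defines a morphism of local systems $\varepsilon\colon g^*R\to\mathbf Z$ with $\varepsilon(e_1-e_0)=1$.

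For a local system $M$ on $Y$, consider the composite
$$H^{j+1}(Y,A;M\otimes R)\to H^j(Z;g^*M\otimes g^*R)\to H^j(Z;g^*M).$$
The first map is pullback to $(Z\times[0,1],Z\times\{0,1\})$ followed by the suspension isomorphism. The second is induced by $\varepsilon$. The composite is natural in $M$. For $b\in H^j(Y;M)$, it sends
$$b\smile\delta e\ \longmapsto\ \pm\,g^*b\smile(e_1-e_0)\ \longmapsto\ \pm\,g^*b.$$
The source commutes with direct sums in $M$, because there are finitely many cells outside $A$. So if $M$ is a direct sum, $g^*b$ comes from a finite subsum. ∎

**Theorem 7.3.** A weak proper homotopy equivalence $f\colon U\to V$ of connected, finite-dimensional, locally finite simplicial complexes is a proper homotopy equivalence.

*Proof.* Using proper simplicial approximation and the mapping cylinder, we may assume that $f$ is the inclusion of a subcomplex. Let $g\colon V\to U$ be a weak proper homotopy inverse. Choose subcomplexes $V=V_0\supset V_1\supset\cdots$ with empty intersection, each omitting finitely many simplices, and put $U_n=U\cap V_n$. Each $U_n$ and $V_n$ has finitely many components. After passing to a subsequence, we have the following for every $n$.

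- The map $g$ sends $V_{n+1}$ into $U_n$.
- Its restriction to $U_{n+1}$ is homotopic in $U_n$ to the inclusion.
- Its restriction to $V_{n+1}$ is homotopic in $V_n$ to the inclusion.

*A single end.* Let $X_0\supset X_1\supset\cdots$ be components of $U_0,U_1,\dots$, and let $Y_n$ be the component of $V_n$ containing $X_n$. Choose base points in the $X_n$, and join consecutive ones by paths in $X_n$. Moving base points along these paths turns the inclusions $(Y_{n+1},X_{n+1})\to(Y_n,X_n)$ into pointed maps of pairs. By connectedness, $g(Y_{n+1})\subset X_n$, and the homotopies above stay in $X_n$ and $Y_n$. So $\mathbf X\to\mathbf Y$ is a free equivalence, with $\mu=\lambda+1$ in Definition 2.5. Let $\gamma_n\in\pi_1Y_n$ be the tracks from Lemma 4.1.

We claim that this morphism is $\pi_1$-surjective. If $\gamma_n$ lies in the image of $\pi_1Y_{n+1}$, then by Lemma 4.1(1) that image is contained in the image of $\pi_1X_n$. If this happens for infinitely many $n$, the claim follows.

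Otherwise, for all large $n$, Lemma 4.1(2) allows us to apply Lemma 7.2 to the pair $(Y_n,Y_n\cap V_{n+1})$. It shows that $X_{n+1}\to Y_n$ is small. The map $Y_{n+2}\to Y_n$ factors through it up to free homotopy, so $\mathbf Y$ is tame. The claim now follows from Proposition 4.2.

By Lemmas 4.3 and 4.5, every $n$ admits $m$ such that $\pi_k(Y_m,X_m)\to\pi_k(Y_n,X_n)$ is trivial for all $k\ge1$.

*All ends at once.* Fix $n$. Let $X$ be a component of $U_m$, where $m\ge n$, and let $Y$ be the component of $V_m$ containing it. Call $X$ *good* if every map $(D^k,S^{k-1})\to(Y,X)$ with $k\ge1$ deforms in $V_n$, rel boundary, into $U_n$. A component contained in a good one is good. We have just shown that every infinite nested sequence of components has a good term. By König's lemma, all components of $U_m$ are good for some $m$.

It follows that every map $(D^k,S^{k-1})\to(V_{m+1},U_{m+1})$ with $k\ge0$ deforms in $V_n$, rel boundary, into $U_n$. For $k=0$, use the homotopy from the inclusion to $g$. For $k\ge1$, it suffices to know that the boundary lies in a single component of $U_m$. This is automatic for $k\ge2$, and for $k=1$ it follows by applying $g$ to the path.

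*The deformation.* Suppose the identity of $V$ has been deformed, properly and rel $U$, to a map $\varphi$ sending the $(k-1)$-skeleton into $U$. Since $U\subset V$ is a homotopy equivalence, the restriction of $\varphi$ to each $k$-simplex outside $U$ deforms into $U$ rel boundary. Since $\varphi$ is proper, the preceding paragraph lets us choose these deformations so that, for each $n$, all but finitely many take place in $V_n$. They assemble into a proper homotopy on $U\cup V^{(k)}$, which extends simplex by simplex to a proper homotopy on $V$. After $\dim V+1$ steps we obtain a proper deformation retraction of $V$ onto $U$. ∎

## 8. Application: Stacks over compact spaces

We return to the setting of §1.1. Sets of homotopy classes do not satisfy descent, but mapping spaces do. Theorem 5.4 therefore yields a gluing theorem for shape equivalences.

**Corollary 8.1.** Let $f\colon X\to Y$ be a map of compact spaces, and let $Y$ be the union of closed subsets $Y_1$ and $Y_2$. Suppose that each $A\in\{Y_1,Y_2,Y_1\cap Y_2\}$ has finite shape dimension and that $f^{-1}(A)\to A$ is a shape equivalence. Then $f$ is a strong shape equivalence.

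*Proof.* By Lemma 2.2(2), $\operatorname{Map}(Y,K)$ is the homotopy pullback of $\operatorname{Map}(Y_1,K)$ and $\operatorname{Map}(Y_2,K)$ over $\operatorname{Map}(Y_1\cap Y_2,K)$. The same holds for the preimages in $X$. Apply Theorem 5.4 to the three terms. ∎

**Corollary 8.2.** Let $f\colon X\to Y$ be a shape equivalence of compact spaces, let $E\to B$ be a Hurewicz fibration between spaces of CW homotopy type, and let $c\colon Y\to B$ be a map. Suppose that $Y$ has finite shape dimension, or that $E$ and $B$ are truncated. Then pullback along $f$ is a weak equivalence from the space of sections of $c^*E$ to the space of sections of $f^*c^*E$.

*Proof.* These spaces are the fibers, over $c$ and $cf$, of the Kan fibrations $\operatorname{Map}(Y,E)\to\operatorname{Map}(Y,B)$ and $\operatorname{Map}(X,E)\to\operatorname{Map}(X,B)$. Apply Theorem 5.4 to $E$ and $B$. ∎

**Example 8.3.** Let $f\colon X\to Y$ be a shape equivalence of compact spaces, and let $G$ be a Lie group or a discrete group. Principal $G$-bundles over compact spaces are numerable, so $f$ induces a bijection on their isomorphism classes. Isomorphisms between two given bundles are sections of a pullback of the bundle $(\mathrm EG\times\mathrm EG)/G\to\mathrm BG\times\mathrm BG$.

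If $G$ is discrete, Corollary 8.2 shows that $f^*$ is an equivalence of the groupoids of principal $G$-bundles, with no assumption on dimension. If $G$ is a Lie group and $Y$ has finite shape dimension, it shows that $f^*$ induces weak equivalences of all gauge groups.

For a simplicial presheaf $F$ on topological spaces, write $\mathcal CF(X)=\operatorname{hocolim}_nF(\Delta^n\times X)$. Call $\mathcal CF$ *continuous* if $\operatorname{hocolim}\mathcal CF(P_\lambda)\to\mathcal CF(\lim P_\lambda)$ is a weak equivalence for every directed inverse system of compact polyhedra.

**Corollary 8.4.** Suppose $F$ satisfies homotopy descent for numerable open covers and $\mathcal CF$ is continuous. Let $f\colon X\to Y$ be a shape equivalence of compact spaces. If $Y$ has finite shape dimension, or if $\mathcal CF(*)$ is truncated, then $\mathcal CF(Y)\to\mathcal CF(X)$ is a weak equivalence.

*Proof.* Put $K=|\mathcal CF(*)|$. By Pavlov [2022, §8], the presheaf $\mathcal CF$ is homotopy invariant, and on polyhedra it is naturally weakly equivalent to $\operatorname{Map}(-,K)$. We may thus assume that $f$ is an inclusion. By continuity and Lemma 2.3, the map $\mathcal CF(f)$ is weakly equivalent to $\operatorname{Map}(f,K)$. Apply Theorem 5.4. ∎
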